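\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}

\title[The endpoint Fefferman-Stein inequality for rectangles]
{The endpoint Fefferman-Stein inequality for rectangles and arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{42B25, 46E30}
\keywords{Strong maximal operator, endpoint Fefferman-Stein inequality,
covering lemmas, Sawyer-type inequalities}

\begin{document}

\begin{abstract}
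Let $M$ be the strong maximal operator on $\R^n$. We prove that in every
dimension, and for every weight $u$,
$$
u(\{Mf>t\})\leq C_n\int_{\R^n}\frac{|f|}{t}
\log^{n-1}\Big(e+\frac{|f|}{t}\Big)Mu,\quad t>0.
$$
This is the Jessen-Marcinkiewicz-Zygmund theorem in Fefferman-Stein form, with
the optimal power of the logarithm. It was known for strong $A_\infty$ weights,
with a constant depending on the weight.

The proof rests on an exponential estimate of C\'ordoba-Fefferman type in which
no rectangle is discarded, so that a single decomposition works for all weights
at once. As applications, we obtain the optimal growth of the $L^p$ constants as
$p\to1$, the sharp $A_1$ bound at the endpoint, a Sawyer-type inequality in which
one weight is arbitrary, and a sharp restricted weak type estimate for the
multi-variable strong maximal operator.
\end{abstract}

\maketitle

\section{Introduction}

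The name ``Fefferman-Stein inequality'' comes from \cite{FS}, where it is shown
that the Hardy-Littlewood maximal operator $M_{\mathcal Q}$, defined with cubes,
satisfies
\begin{equation}\label{eqfs}
u(\{M_{\mathcal Q}f>t\})\leq\frac{C_n}{t}\int_{\R^n}|f|\,M_{\mathcal Q}u,\quad t>0.
\end{equation}
Its strength is that nothing is assumed about the weight $u$. It contains the
weak type $(1,1)$ for $A_1$ weights, which is the case $v=1$ of the mixed
inequalities for $M_{\mathcal Q}(fv)/v$ of E. Sawyer \cite{Sa} and of
D. Cruz-Uribe, J. M. Martell and C. P\'erez \cite{CUMP}. C. P\'erez and
E. Roure-Perdices \cite{PR} carried those inequalities to Lorentz spaces. They
also characterized the restricted weak type bounds of the multi-variable maximal
operator for arbitrary tuples of weights \cite[Theorem 5.1]{PR}, a result that
includes \eqref{eqfs}. Arbitrary weights are admissible there because every
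family of cubes has a subcover of Besicovitch type, with bounded overlap.

Our starting point is the question of what remains when no such subcover exists.
The basic example is the strong maximal operator
$$
Mf(x):=\sup_{R\ni x}\frac1{|R|}\int_R|f|,\quad x\in\R^n,
$$
where $R$ runs over the rectangles with sides parallel to the axes. The theorem
of B. Jessen, J. Marcinkiewicz and A. Zygmund \cite{JMZ} states that
$$
|\{Mf>t\}|\leq C_n\int_{\R^n}\Phi_n\Big(\frac{|f|}t\Big),
\qquad \Phi_n(s):=s\log^{n-1}(e+s).
$$
The natural counterpart of \eqref{eqfs} is therefore
\begin{equation}\label{eqmain}
u(\{Mf>t\})\leq C\int_{\R^n}\Phi_n\Big(\frac{|f|}t\Big)Mu,\quad t>0.
\end{equation}

For $u$ in the strong $A_\infty$ class, and with $C$ depending on $u$, the
inequality \eqref{eqmain} was proved by T. Mitsis \cite{Mi} for $n=2$, and by
T. Luque and I. Parissis \cite{LP} for all $n$. Its $L^p$ version had been
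obtained under the same hypothesis by K.-C. Lin \cite{Lin} and C. P\'erez
\cite{Pe}. For general weights, the published results replace $Mu$ by a larger
function. Iterating \eqref{eqfs} yields a composition of $n$ one-dimensional
maximal operators. H. Saito and H. Tanaka \cite{ST} reached $M(M_{\mathcal Q}u)$
in the plane, and recorded the problem of reaching $Mu$; see \cite{Ta} for higher
dimensions. The obstruction lies in the covering lemma of A. C\'ordoba and
R. Fefferman \cite{CF}. It discards the rectangles that are mostly covered by
others, and a general weight may live entirely on the part that is lost.

In Theorem~\ref{main} we prove \eqref{eqmain} for every weight and every $n$,
with $C$ depending only on $n$. The power $n-1$ cannot be lowered, even for
$u=1$.

We deduce this from a covering theorem that discards nothing. List a finite
family of dyadic rectangles $R_1,R_2,\dots$ so that the lengths of their last
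sides do not increase, and set
\begin{equation}\label{eqT}
E_j:=R_j\setminus\bigcup_{i<j}R_i,\qquad
T_u:=\sum_j\frac{u(E_j)}{|R_j|}\chi_{R_j}.
\end{equation}
The overlap of the rectangles may be arbitrarily large. Nevertheless,
Theorem~\ref{covering} shows that for every weight $u$,
\begin{equation}\label{eqcover}
\int_{\R^n}T_u\exp\bigg(c_n\Big(\frac{T_u}{Mu}\Big)^{\frac1{n-1}}\bigg)
\leq C_n\,u\Big(\bigcup_jR_j\Big).
\end{equation}
Ordering by one side is the idea of \cite{CF}. The plan of deriving
\eqref{eqmain} from the exponential integrability of $T_u/Mu$ is taken from
\cite{LP}, where it is carried out for a sparse subfamily and $u\in A_\infty$.

Although every quantity in \eqref{eqcover} is positive, our proof uses
cancellation. We freeze the last variable and expand the integral of $T_u$ over a
test set in the Haar system of the other $n-1$ variables. By the way the sets
$E_j$ are defined, each Haar function interacts with at most one of them, and
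the Cauchy-Schwarz inequality leaves two square sums. Both can be estimated one
variable at a time, and each variable costs exactly one logarithm. The first
estimate, Lemma~\ref{test}, is a weighted square function inequality of a
familiar kind (compare \cite{Wi}). The second, Lemma~\ref{energy}, is in the
spirit of K. Merryfield's inequality for the area integral \cite{Me}.

Section~\ref{secapp} contains consequences of \eqref{eqmain}. One is that the
endpoint constant for a strong $A_1$ weight is linear in $[u]_{A_1}$ in every
dimension, whereas iteration gives $[u]_{A_1}^n$. By contrast, A. Lerner
\cite{Le} has recently shown that the linear $A_2$ bound fails for $M$; see
\cite{OR} for upper bounds. Finally, since the sets $E_j$ do not depend on the
weight, \eqref{eqcover} can be applied to several weights simultaneously. In
Section~\ref{secmulti} we use this to return to the multi-variable restricted
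weak setting of \cite{PR}.

\section{Preliminaries}

\subsection{Weights and notation}

A weight is a non-negative locally integrable function. We write
$u(E):=\int_Eu$ and $\av gR:=|R|^{-1}\int_Rg$. The strong $A_1$ constant
$[u]_{A_1}$ is the least $C$ such that $Mu\leq Cu$ almost everywhere. The
function $Mu$ may be infinite, and we agree that $0\cdot\infty=0$. Throughout,
$n\geq2$ and $d:=n-1$. The notation $A\lesssim B$ means that $A\leq CB$, with $C$
depending only on the dimension unless a subscript says otherwise.

\subsection{Dyadic grids}\label{grids}

There are two dyadic grids on $\R$ such that every bounded interval $I$ is
contained in an interval of one of them of length at most $6|I|$ (see \cite{HP}).
Taking products, we get $2^n$ families $\mathscr D$ of rectangles, which we call
product grids, such that
\begin{equation}\label{eqthird}
Mf\leq6^n\max_{\mathscr D}M^{\mathscr D}f,
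\end{equation}
where $M^{\mathscr D}$ is the maximal operator over $\mathscr D$.

Most of the work takes place in a finite model. Fix $N$, and let $\D$ be the set
of dyadic subintervals of $[0,1)$ of length at least $2^{-N}$. Those of length
$2^{-N}$ are called \emph{leaves}, and any other $I\in\D$ has two halves
$I_\pm\in\D$. We write $\D^k$ for the products of $k$ intervals of $\D$, and we
call a product of leaves a \emph{cell}. In this model, all functions on $[0,1)^k$
are real and constant on cells, and all sets are unions of cells. For $k=0$, the
space is one point of mass one. No constant will depend on $N$. Doob's
inequality, applied in each variable, shows that the maximal operator $M_k$ over
$\D^k$ satisfies
\begin{equation}\label{eqdoob}
\int(M_kg)^2\leq4^k\int g^2.
\end{equation}

\subsection{Haar coefficients}

Let $h_I:=\chi_I$ if $I\in\D$ is a leaf, and $h_I:=\chi_{I_+}-\chi_{I_-}$
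otherwise. For $Q=I_1\times\dots\times I_k\in\D^k$, define
$$
h_Q:=h_{I_1}\otimes\dots\otimes h_{I_k},\qquad \widehat g(Q):=\av{gh_Q}Q.
$$
In one variable, $\av g{I_\pm}=\av gI\pm\widehat g(I)$ if $I$ is not a leaf, and
$\widehat g(I)=\av gI$ if it is. Parseval's identity on $A\in\D$ reads
$$
|A|\av wA\av gA
=\sum_{I\subseteq A\text{ leaf}}|I|\widehat w(I)\widehat g(I)
-\sum_{I\subseteq A\text{ not a leaf}}|I|\widehat w(I)\widehat g(I).
$$
Taking tensor products of this bilinear identity, we get that for $A\in\D^k$,
\begin{equation}\label{eqparseval}
|A|\av wA\av gA\leq\sum_{Q\in\D^k,\,Q\subseteq A}|Q|\,|\widehat w(Q)|\,|\widehat g(Q)|.
\end{equation}

\section{The endpoint inequality for the strong maximal operator}\label{secmain}

Up to and including Theorem~\ref{core}, we work in the finite model. We begin
with the two square sums announced in the introduction. What matters in both is
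the dependence on $\varepsilon$.

\begin{lemma}\label{test}
Let $0<\varepsilon\leq\frac12$, and let $g$ and $\sigma\geq0$ be functions on
$[0,1)^k$, with $g=0$ wherever $\sigma=0$. Then, with the convention $0/0=0$,
$$
\sum_{Q\in\D^k}|Q|\frac{\widehat g(Q)^2}{\av\sigma Q^{1-\varepsilon}}
\leq\Big(\frac6\varepsilon\Big)^k\int\frac{g^2}{\sigma^{1-\varepsilon}}.
$$
\end{lemma}

\begin{proof}
Let $k=1$ and $\kappa:=1-\varepsilon$. We claim that if $I$ is not a leaf, then
\begin{equation}\label{eqtwo}
\frac12\sum_\pm\frac{\av g{I_\pm}^2}{\av\sigma{I_\pm}^\kappa}
\geq\frac{\av gI^2}{\av\sigma I^\kappa}
+\frac\varepsilon5\,\frac{\widehat g(I)^2}{\av\sigma I^\kappa}.
\end{equation}
This is trivial if $\av\sigma I=0$, so by homogeneity we may assume that
$\av\sigma{I_\pm}=1\pm c$, with $|c|\leq1$. Write $x:=\av gI$, $b:=\widehat g(I)$,
and $(1\pm c)^\kappa=y\pm z$. In the binomial series of $(1+c)^\kappa$, the odd
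coefficients are positive and the even ones, after the constant term, are
negative. Hence,
$$
1-y\geq\frac{\kappa\varepsilon}2c^2\geq\frac\varepsilon4c^2,
\qquad |z|\leq2^{\kappa-1}|c|\leq|c|.
$$
For any real $t_\pm$, we have that
$(x\pm b)^2/(y\pm z)\geq2(x\pm b)t_\pm-t_\pm^2(y\pm z)$. Take
$t_\pm:=x\pm\theta b$, with $\theta:=\varepsilon/5$, and average. The left-hand
side of \eqref{eqtwo} is then at least
\begin{align*}
2x^2+2\theta b^2-(x^2+\theta^2b^2)y-2\theta xbz
&\geq x^2+\frac\varepsilon4x^2c^2+(2\theta-\theta^2)b^2-2\theta|xbc|\\
&\geq x^2+\Big(2\theta-\frac{5\theta^2}\varepsilon\Big)b^2
=x^2+\frac\varepsilon5b^2,
\end{align*}
as claimed. If we multiply \eqref{eqtwo} by $|I|$ and add, the sum telescopes, so
the intervals that are not leaves contribute at most
$\frac5\varepsilon\int g^2\sigma^{-\kappa}$. The leaves contribute exactly
$\int g^2\sigma^{-\kappa}$. This proves the case $k=1$.

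For $k>1$, write $Q=I\times J$, with $J\in\D^{k-1}$. For fixed $I$, apply the
case $k-1$ to the functions $y\mapsto\widehat{g(\cdot,y)}(I)$ and
$y\mapsto\av{\sigma(\cdot,y)}I$. Then sum in $I$ using the case $k=1$ for each
$y$.
\end{proof}

In the second square sum, the functions $w_j$ may be as large as we please. Only
their averages over rectangles that meet the support of $F$ are controlled.

\begin{lemma}\label{energy}
Let $0<\varepsilon\leq\frac12$ and $p:=1+\varepsilon$. Take finitely many
rectangles $A_j\in\D^k$ and functions $w_j$ on $[0,1)^k$, and let $F\geq0$.
Suppose that
\begin{equation}\label{eqhyp}
\sum_{j:\,A_j\supseteq Q}\av{w_j}Q^2\leq1
\quad\text{for every $Q\in\D^k$ such that $\av FQ>0$}.
\end{equation}
Then,
$$
\sum_j\sum_{Q\subseteq A_j}|Q|\,\widehat{w_j}(Q)^2\av FQ^p
\leq\Big(\frac{96}\varepsilon\Big)^k\int F^p.
$$
\end{lemma}

\begin{proof}
For $\varphi\geq0$ on $[0,1)$ and $I\in\D$, let
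$e_I(\varphi):=\widehat\varphi(I)^2\av\varphi I^{p-2}$, understood to be zero if
$\av\varphi I=0$. We first show that for every function $g$ and every $A\in\D$,
\begin{equation}\label{eqswap}
\sum_{I\subseteq A}|I|\,\widehat g(I)^2\av\varphi I^p
\leq16\sum_{I\subseteq A}|I|\av gI^2\,e_I(\varphi).
\end{equation}
If $|\beta|\leq1$ and $(1\pm\beta)^p=y\pm z$, then $y\geq1$ and $|z|\leq2|\beta|$.
Thus, for real $x$ and $a$,
$$
\frac12\sum_\pm(x\pm a)^2(1\pm\beta)^p=(x^2+a^2)y+2xaz
\geq x^2+\frac{a^2}2-8x^2\beta^2.
$$
Put $\Psi(I):=|I|\av gI^2\av\varphi I^p$. If $I$ is not a leaf, the last
inequality, with $x=\av gI$, $a=\widehat g(I)$ and
$\beta=\widehat\varphi(I)/\av\varphi I$, gives
$$
|I|\,\widehat g(I)^2\av\varphi I^p
\leq2\big(\Psi(I_+)+\Psi(I_-)-\Psi(I)\big)+16|I|\av gI^2e_I(\varphi).
$$
This is also true when $\av\varphi I=0$. If $I$ is a leaf, then
$\Psi(I)=|I|\widehat g(I)^2\av\varphi I^p=|I|\av gI^2e_I(\varphi)$. Adding over
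$I\subseteq A$ and telescoping, we obtain \eqref{eqswap}.

We now argue by induction on $k$. For $k=0$, the statement is immediate from
\eqref{eqhyp}. For $k\geq1$, write $A_j=I_j\times J_j$, with $I_j\in\D$, and for
$I\in\D$ and $y\in[0,1)^{k-1}$, define
$$
w_{j,I}(y):=\av{w_j(\cdot,y)}I,\qquad F_I(y):=e_I(F(\cdot,y))^{1/p}.
$$
Fix $j$ and $J\subseteq J_j$, and consider the functions of one variable
$g(s):=\widehat{w_j(s,\cdot)}(J)$ and $\varphi(s):=\av{F(s,\cdot)}J$. They satisfy
$$
\widehat g(I)=\widehat{w_j}(I\times J),\qquad
\av gI=\widehat{w_{j,I}}(J),\qquad
\av\varphi I=\av F{I\times J}.
$$
Moreover,
$|\widehat{F(\cdot,y)}(I)|=F_I(y)^{p/2}\av{F(\cdot,y)}I^{1-p/2}$. Averaging over
$y\in J$ and using H\"older's inequality, we get that
$|\widehat\varphi(I)|\leq\av{F_I}J^{p/2}\av\varphi I^{1-p/2}$; that is,
$e_I(\varphi)\leq\av{F_I}J^p$. By \eqref{eqswap}, the sum to be estimated is
therefore at most
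$$
16\sum_{I\in\D}|I|\sum_{j:\,I_j\supseteq I}\sum_{J\subseteq J_j}
|J|\,\widehat{w_{j,I}}(J)^2\av{F_I}J^p.
$$
If $\av{F_I}J>0$, then $\av F{I\times J}>0$. So for each $I$, the rectangles $J_j$
and functions $w_{j,I}$ with $I_j\supseteq I$ satisfy \eqref{eqhyp} with respect
to $F_I$. By the induction hypothesis, the last display is at most
$$
16\Big(\frac{96}\varepsilon\Big)^{k-1}\int\sum_{I\in\D}|I|\,e_I(F(\cdot,y))\,dy
\leq\Big(\frac{96}\varepsilon\Big)^k\int F^p,
$$
where we have used Lemma~\ref{test} in one variable, with $g=\sigma=F(\cdot,y)$.
\end{proof}

The exponents $1+\varepsilon$ and $1-\varepsilon$ in these two lemmas do not
match. The mismatch is harmless on rectangles where the test set is not too thin,
and the next lemma lets us avoid the others.

\begin{lemma}\label{prune}
Let $B,\Omega\subseteq[0,1)^d$, and $0<\delta<1$. There exists $B'\subseteq B$ such
that $|B\setminus B'|\leq d\delta|\Omega|$, and $\av{\chi_B}Q\geq\delta^d$ for every
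$Q\in\D^d$ that is contained in $\Omega$ and meets $B'$.
\end{lemma}

\begin{proof}
An $i$-segment is a rectangle of $\D^d$ all of whose sides, except possibly the
$i$-th, are leaves. Let $B_0:=B$, and obtain $B_i$ from $B_{i-1}$ by removing
every $i$-segment $S\subseteq\Omega$ with $|S\cap B_{i-1}|<\delta|S|$. The maximal
such segments are disjoint, so $|B_{i-1}\setminus B_i|\leq\delta|\Omega|$. Take
$B':=B_d$.

We show by induction on $i$ that if $Q\subseteq\Omega$ meets $B_i$, and the last
$d-i$ sides of $Q$ are leaves, then $\av{\chi_B}Q\geq\delta^i$. For $i=0$, $Q$ is a
cell of $B$. For $i\geq1$, let $S\subseteq Q$ be an $i$-segment that meets $B_i$
and has the same $i$-th side as $Q$. Since $S$ was not removed, a proportion at
least $\delta$ of its cells lies in $B_{i-1}$. Cut $Q$ into slices by dividing its
$i$-th side into leaves. Each slice contains exactly one cell of $S$, so a
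proportion at least $\delta$ of the slices meets $B_{i-1}$. In each of these, $B$
has density at least $\delta^{i-1}$, and the claim follows.
\end{proof}

We now isolate the structure that appears when the last variable in \eqref{eqT}
is frozen.

\begin{definition}
A finite sequence of pairs $(A_j,w_j)$, with $A_j\in\D^d$ and $w_j\geq0$, is
\emph{separated} if each $w_j$ vanishes outside $A_j\setminus\bigcup_{i<j}A_i$.
For such a sequence, we write
$$
T:=\sum_j\av{w_j}{A_j}\chi_{A_j},\qquad W:=\max_jM_dw_j,\qquad
\Omega:=\bigcup_jA_j.
$$
\end{definition}

Every subsequence of a separated sequence is separated. Also, for each
$Q\in\D^d$,
\begin{equation}\label{eqsingle}
\text{at most one $j$ with $A_j\supseteq Q$ has $w_j\not\equiv0$ on $Q$,}
\end{equation}
since all the functions that come after the first such $A_j$ vanish on it.

\begin{lemma}\label{level}
Let $(A_j,w_j)$ be separated, $L\geq2$, $t>0$, and $B\subseteq\{W\leq t\}$. There
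exists $B'\subseteq B$ such that
$$
|B\setminus B'|\leq de^{-L}|\Omega|,\qquad \int_{B'}T\leq(24eL)^d\,t\,|B|.
$$
\end{lemma}

\begin{proof}
We may assume that $t=1$. Let $B'$ be given by Lemma~\ref{prune} with
$\delta=e^{-L}$, and put $\varepsilon:=1/L$, $g:=\chi_{B'}$, and
$\phi_Q:=\av{\chi_B}Q$. By \eqref{eqparseval},
$$
\int_{B'}T=\sum_j|A_j|\av{w_j}{A_j}\av g{A_j}
\leq\sum_j\sum_{Q\subseteq A_j}|Q|\,|\widehat{w_j}(Q)|\,|\widehat g(Q)|.
$$
In a non-zero term, $Q$ lies in $\Omega$ and meets $B'$. Hence,
$\phi_Q\geq e^{-dL}$, and
$$
1\leq e^d\phi_Q^{\varepsilon}
=e^d\phi_Q^{(1+\varepsilon)/2}\phi_Q^{-(1-\varepsilon)/2}.
$$
By \eqref{eqsingle}, each $Q$ occurs in at most one non-zero term, so the
Cauchy-Schwarz inequality yields
$$
\int_{B'}T\leq e^d
\Big(\sum_j\sum_{Q\subseteq A_j}|Q|\,\widehat{w_j}(Q)^2\phi_Q^{1+\varepsilon}\Big)^{1/2}
\Big(\sum_{Q\in\D^d}|Q|\frac{\widehat g(Q)^2}{\phi_Q^{1-\varepsilon}}\Big)^{1/2}.
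$$
If $\phi_Q>0$, then $Q$ contains a point where $W\leq1$, so $\av{w_j}Q\leq1$ for
all $j$. Together with \eqref{eqsingle}, this gives \eqref{eqhyp} for $F=\chi_B$.
By Lemma~\ref{energy}, the first sum is at most $(96L)^d|B|$. By
Lemma~\ref{test}, with $\sigma=\chi_B$, the second is at most $(6L)^d|B|$. Since
$96\cdot6=24^2$, the proof is complete.
\end{proof}

The previous lemma deals with one level of $W$ at a time. The next step is to add
up all the levels without losing any power of $L$.

\begin{theorem}\label{core}
There exist $c,C>0$, depending only on $d$, such that every separated sequence
satisfies
$$
\int_{\{T>0\}}T\exp\bigg(c\Big(\frac TW\Big)^{1/d}\bigg)\leq C\int T.
$$
\end{theorem}

\begin{proof}
Write $\mu_j:=\int w_j$, so that $\int T=\sum_j\mu_j$. We may discard the indices
with $\mu_j=0$. Fix $L\geq2$, and let
$$
\delta:=e^{-L},\qquad L':=(2d+2)L,\qquad \Lambda:=8(24eL')^d.
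$$
It suffices to show that
\begin{equation}\label{eqtail}
\int_{\{T>\Lambda W\}}T\lesssim Le^{-L}\int T.
\end{equation}
Indeed, $\Lambda^{1/d}$ is a dimensional multiple of $L$, so \eqref{eqtail} says
that $(T/W)^{1/d}$ has an exponential tail with respect to the measure $T\,dx$.
For $k\in\mathbb Z$, define
$$
B_k:=\{2^k<T\leq2^{k+1}\}\cap\{T>\Lambda W\},\qquad
\rho_{j,k}:=\av{\chi_{B_k}}{A_j}.
$$

We first dispose of the rectangles in which $B_k$ has density larger than
$\delta$. Fix $k$, and let $T_k$ and $\Omega_k$ correspond to the subsequence of
the indices $j$ with $\rho_{j,k}>\delta$. By \eqref{eqdoob},
$|\Omega_k|\leq4^d\delta^{-2}|B_k|$. On $B_k$ we have that $W\leq2^{k+1}/\Lambda$.
Hence, Lemma~\ref{level}, applied to this subsequence with $L'$ in place of $L$,
provides $B_k'\subseteq B_k$ such that
$$
|B_k\setminus B_k'|\leq d4^de^{-2dL}|B_k|\leq\frac{|B_k|}2,
\qquad \int_{B_k'}T_k\leq\frac{2^k|B_k|}4.
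$$
Since $\int_{B_k'}T\geq2^k|B_k|/2$, we get that
$2^k|B_k|\leq4\int_{B_k}(T-T_k)$. Summing in $k$,
\begin{equation}\label{eqthin}
\int_{\{T>\Lambda W\}}T\leq8\sum_j\mu_j\sum_{k:\,\rho_{j,k}\leq\delta}\rho_{j,k}.
\end{equation}

Next, we show that on average each rectangle meets few levels of $T$. Since
$T>0$ on $A_j$, there is a least integer $k_j$ such that
\begin{equation}\label{eqquantile}
|A_j\cap\{T\leq2^{k_j+1}\}|>\delta|A_j|.
\end{equation}
Let $r:=\lceil5L\rceil$, so that $2^{-r}\leq\delta^3$, and write
$g_k:=\chi_{\{T>2^{k+r}\}}$. In the inner sum of \eqref{eqthin}, the terms with
$k<k_j$ add up to at most $\delta$, by the minimality of $k_j$. Those with
$k_j\leq k<k_j+r$ add up to at most $r\delta$, and the remaining ones to at most
$\av{g_{k_j}}{A_j}$. Therefore,
\begin{equation}\label{eqthree}
\int_{\{T>\Lambda W\}}T\leq8(r+1)\delta\int T+8\sum_j\mu_j\av{g_{k_j}}{A_j}.
\end{equation}
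For fixed $k$, it follows from \eqref{eqquantile} and \eqref{eqdoob} that
$$
\sum_{j:\,k_j=k}\mu_j\av{g_k}{A_j}^2
\leq\frac1\delta\int_{\{T\leq2^{k+1}\}}T\,(M_dg_k)^2
\leq\frac{4^d2^{k+1}}\delta|\{T>2^{k+r}\}|.
$$
Since $\sum_k2^k|\{T>2^k\}|\leq2\int T$, the sum of these quantities over $k$ is at
most $4^{d+1}\delta^{-1}2^{-r}\int T\leq4^{d+1}\delta^2\int T$. By the
Cauchy-Schwarz inequality, the last sum in \eqref{eqthree} is at most
$2^{d+1}\delta\int T$, and \eqref{eqtail} follows.
\end{proof}

We return to $\R^n$ and prove the covering theorem.

\begin{theorem}\label{covering}
Let $R_1,R_2,\dots$ be finitely many rectangles of a product grid in $\R^n$,
listed so that the lengths of their last sides do not increase, and let $U$ be
their union. For every weight $u$, the function $T_u$ in \eqref{eqT} satisfies
\begin{equation}\label{eqexp}
\int_{\{T_u>0\}}T_u\exp\bigg(c_n\Big(\frac{T_u}{Mu}\Big)^{\frac1{n-1}}\bigg)
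\leq C_n\,u(U).
\end{equation}
Moreover, for every measurable function $g\geq0$,
\begin{equation}\label{eqyoung}
\int_{\R^n}g\,T_u\leq\frac12u(U)+C_n'\int_{\R^n}\Phi_n(g)\,Mu.
\end{equation}
\end{theorem}

\begin{proof}
Each rectangle lies in exactly one cube of the grid of a fixed large size.
Treating these cubes separately and rescaling, we may assume that $R_j\in\D^n$
for some $N$. Let $\bar u$ be obtained by averaging $u$ on cells. Then
$T_{\bar u}=T_u$, and $u$ and $\bar u$ have the same averages over $\D^n$.

Write $R_j=A_j\times K_j$, with $A_j\in\D^d$ and $K_j\in\D$. If $i<j$ and $K_i$
meets $K_j$, then $K_i\supseteq K_j$. Hence, $E_j=G_j\times K_j$, where
$$
G_j:=A_j\setminus\bigcup_{i<j,\ K_i\supseteq K_j}A_i.
$$
Define $w_j(x):=\chi_{G_j}(x)\av{\bar u(x,\cdot)}{K_j}$, so that
$\av{w_j}{A_j}=u(E_j)/|R_j|$.

Fix $z\in[0,1)$. The pairs $(A_j,w_j)$ with $z\in K_j$ form a separated sequence,
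whose function $T$ is $T_u(\cdot,z)$. Its function $W$ is at most $Mu(\cdot,z)$,
because $\av{w_j}Q\leq\av u{Q\times K_j}$ for every $Q\in\D^d$. Applying
Theorem~\ref{core} and integrating in $z$, we obtain \eqref{eqexp}, since
$\int T_u=\sum_ju(E_j)=u(U)$.

To prove \eqref{eqyoung}, let $\psi$ be the exponential factor in \eqref{eqexp},
and consider a point where $T_u>0$. If $2C_ng\leq\psi$, then
$gT_u\leq T_u\psi/(2C_n)$. Otherwise,
$T_u\leq(c_n^{-1}\log(2C_ng))^{n-1}Mu$, so $gT_u\lesssim\Phi_n(g)Mu$. It remains to
integrate and use \eqref{eqexp}.
\end{proof}

Our main result follows at once.

\begin{theorem}\label{main}
There exists a constant $C>0$, depending only on $n$, such that for every weight
$u$, every measurable function $f$, and every $t>0$,
$$
u(\{x\in\R^n:Mf(x)>t\})
\leq C\int_{\R^n}\frac{|f|}t\log^{n-1}\Big(e+\frac{|f|}t\Big)Mu.
$$
\end{theorem}

\begin{proof}
By \eqref{eqthird}, homogeneity, and the bound $\Phi_n(6^ns)\lesssim\Phi_n(s)$, it
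is enough to estimate $u(\{M^{\mathscr D}f>1\})$ for a product grid $\mathscr D$.
This set is a countable union of rectangles $R\in\mathscr D$ with $\av{|f|}R>1$.
Take finitely many of them, ordered as in Theorem~\ref{covering}, and let $U$ be
their union. By \eqref{eqyoung},
$$
u(U)\leq\sum_ju(E_j)\av{|f|}{R_j}=\int_{\R^n}|f|\,T_u
\leq\frac12u(U)+C_n'\int_{\R^n}\Phi_n(|f|)\,Mu.
$$
As $u(U)$ is finite, we can absorb the first term on the right. We conclude by
monotone convergence.
\end{proof}

\begin{remark}\label{sharp}
For $f=\chi_{[0,1]^n}$, we have that $Mf(x)\geq(x_1\cdots x_n)^{-1}$ on
$[1,\infty)^n$. Thus,
\begin{equation}\label{eqexample}
|\{Mf>\lambda\}|\gtrsim\lambda^{-1}\log^{n-1}(1/\lambda),\quad0<\lambda\leq1/2,
\end{equation}
and the power $n-1$ in Theorem~\ref{main} is optimal. So is the exponent
$\frac1{n-1}$ in \eqref{eqexp}, since a larger one would lower that power.
\end{remark}

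\section{Applications}\label{secapp}

We now draw three consequences from Theorem~\ref{main}. The first is that, as
$p\to1$, an arbitrary weight costs nothing in the growth of the $L^p$ constants.

\begin{theorem}\label{lp}
For $1<p<\infty$, every weight $u$, and every measurable function $f$,
$$
\Vert Mf\Vert_{L^{p,\infty}(u)}\lesssim(p')^{n-1}\Vert f\Vert_{L^p(Mu)},
\qquad
\Vert Mf\Vert_{L^p(u)}\lesssim(p')^n\Vert f\Vert_{L^p(Mu)}.
$$
Neither power of $p'$ can be lowered.
\end{theorem}

\begin{proof}
Since $\{Mf>t\}\subseteq\{M(f\chi_{\{|f|>t/2\}})>t/2\}$, Theorem~\ref{main} gives
$$
u(\{Mf>t\})\lesssim\int_{\{2|f|>t\}}\Phi_n\Big(\frac{2|f|}t\Big)Mu.
$$
The first inequality follows from the bound $\Phi_n(s)\lesssim(p')^{n-1}s^p$,
valid for $s\geq1$. For the second, multiply by $pt^{p-1}$, integrate in $t$, and
use that $p\int_1^\infty\Phi_n(s)s^{-p-1}ds\lesssim(p')^n$.

For the sharpness, take $u=1$ and $f=\chi_{[0,1]^n}$. Then
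$\Vert Mf\Vert_{L^p}^p\geq(p-1)^{-n}$, and \eqref{eqexample} with
$\lambda=e^{-p'}$ shows that
$\Vert Mf\Vert_{L^{p,\infty}}^p\gtrsim e^{-p}(p')^{n-1}$.
\end{proof}

The second application is the sharp form of the endpoint estimate of R. Bagby and
D. Kurtz \cite{BK} for strong $A_1$ weights.

\begin{theorem}\label{aone}
If $[u]_{A_1}<\infty$, then for every measurable function $f$ and every $t>0$,
$$
u(\{Mf>t\})\lesssim[u]_{A_1}\int_{\R^n}\Phi_n\Big(\frac{|f|}t\Big)u.
$$
The linear dependence on $[u]_{A_1}$ is optimal.
\end{theorem}

\begin{proof}
The inequality follows from Theorem~\ref{main}, since $Mu\leq[u]_{A_1}u$. Given
$H>1$, let $u=1$ on $[0,1]^n$ and $u=H$ elsewhere, so that $[u]_{A_1}\leq H$. For
$f=\chi_{[0,1]^n}$ and $t=1/3$, the left-hand side is at least $H$, while the
integral equals $\Phi_n(3)$.
\end{proof}

The third application is an endpoint Sawyer-type inequality for rectangles in
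which only the weight inside the level set is subject to a condition. Write
$M_vg(x):=\sup_{R\ni x}v(R)^{-1}\int_R|g|v$.

\begin{theorem}\label{sawyer}
Let $v(x)=v_1(x_1)\cdots v_n(x_n)$, where $v_1,\dots,v_n$ are positive $A_1$
weights on $\R$. For every $u\geq0$ such that $uv$ is a weight, every measurable
function $f$, and every $t>0$,
$$
uv\Big(\Big\{\frac{M(fv)}v>t\Big\}\Big)
\lesssim\int_{\R^n}\Phi_n\Big(\frac{[v]_{A_1}|f|}t\Big)(M_vu)\,v.
$$
\end{theorem}

\begin{proof}
The $A_1$ condition gives $M(fv)\leq[v]_{A_1}vM_vf$ almost everywhere. Each $v_i$
is doubling, so it has infinite integral on every half-line. Hence, the change of
variables $y_i=\int_0^{x_i}v_i$ is a homeomorphism of $\R^n$ that permutes the
rectangles and carries $v\,dx$ to Lebesgue measure. It turns $M_v$ into $M$, and
Theorem~\ref{main} becomes
$$
uv(\{M_vf>s\})\lesssim\int_{\R^n}\Phi_n(|f|/s)(M_vu)\,v.
$$
Now take $s=t/[v]_{A_1}$.
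\end{proof}

\section{Restricted weak type bounds in the multi-variable setting}\label{secmulti}

The multi-variable strong maximal operator of \cite{GLPT} is defined by
$$
\mathcal M(\vec f)(x):=\sup_{R\ni x}\prod_{i=1}^m\av{|f_i|}R,\quad x\in\R^n.
$$
Given weights $w_1,\dots,w_m$, write $\nu_{\vec w}:=w_1^{1/m}\cdots w_m^{1/m}$.
With cubes in place of rectangles, this operator maps
$L^1(M_{\mathcal Q}w_1)\times\dots\times L^1(M_{\mathcal Q}w_m)$ to
$L^{1/m,\infty}(\nu_{\vec w})$ for arbitrary weights. This was proved in
\cite{LOPTT}, and it is also a case of \cite[Theorem 5.1]{PR}. For related
inequalities with rectangles, see \cite{ZSX}. The following restricted weak type
version holds for arbitrary weights. It does not come from applying
Theorem~\ref{main} to each function separately; the proof uses that the same sets
$E_j$ serve all the weights.

\begin{theorem}\label{multi}
Let $w_1,\dots,w_m$ be weights, and let $f_1,\dots,f_m$ be measurable functions
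with $|f_i|\leq1$. Then, for $0<\lambda<1$,
$$
\lambda\,\nu_{\vec w}(\{\mathcal M(\vec f)>\lambda\})^m
\lesssim_{m,n}\log^{m(n-1)}\Big(\frac e\lambda\Big)
\prod_{i=1}^m\int_{\R^n}|f_i|\,Mw_i.
$$
The power of the logarithm is optimal.
\end{theorem}

\begin{proof}
By the discussion in Section~\ref{grids}, after multiplying $\lambda$ by
$6^{-nm}$, it suffices to estimate $\nu_{\vec w}(U)$, where $U$ is the union of
finitely many rectangles $R_j$ of a product grid such that
$\prod_i\av{|f_i|}{R_j}>\lambda$. Order them as in Theorem~\ref{covering}, and put
$$
a_i:=\int_{\R^n}|f_i|\,T_{w_i}=\sum_jw_i(E_j)\av{|f_i|}{R_j}<\infty.
$$
All the averages are at most $1$, so each of them exceeds $\lambda$, and
$\lambda w_i(U)\leq a_i$. Applying \eqref{eqyoung} with $u=w_i$ and
$g=|f_i|/\lambda$, we get that
$$
a_i\leq\frac{a_i}2+C_n'\log^{n-1}\Big(e+\frac1\lambda\Big)\int_{\R^n}|f_i|\,Mw_i,
$$
and we can absorb the first term on the right. On the other hand, two
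applications of H\"older's inequality give
$$
\lambda^{1/m}\nu_{\vec w}(U)
\leq\sum_j\prod_{i=1}^m\big(w_i(E_j)\av{|f_i|}{R_j}\big)^{1/m}
\leq\prod_{i=1}^ma_i^{1/m}.
$$
Together, these estimates prove the inequality. For the sharpness, take $w_i=1$
and $f_i=\chi_{[0,1]^n}$, and use \eqref{eqexample} at the level $\lambda^{1/m}$.
\end{proof}

\begin{remark}
We close with a question that our method leaves open. Let $q\geq1$, and suppose
that the weights $u$ and $w$ satisfy the restricted weak type condition of
\cite[Section 5]{PR} over rectangles; that is, $(|F|/|R|)^q\leq w(F)/u(R)$ whenever
$F\subseteq R$. Is it true that
$$
u(\{M\chi_F>\lambda\})\lesssim_{n,q}\lambda^{-q}\log^{n-1}(e/\lambda)\,w(F),
\quad0<\lambda<1,
$$
with this exact power of the logarithm? For $q=1$, the answer is affirmative by
Theorem~\ref{main}. For $q>1$, the averages of $u$ may be large on rectangles in
which $F$ is very thin, and hypothesis \eqref{eqhyp} is no longer available.
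\end{remark}

\begin{thebibliography}{99}

\bibitem{BK} R. J. Bagby and D. S. Kurtz, \emph{$L(\log L)$ spaces and weights for
the strong maximal function}, J. Analyse Math. 44 (1984/85).

\bibitem{CF} A. C\'ordoba and R. Fefferman, \emph{A geometric proof of the strong
maximal theorem}, Ann. of Math. 102 (1975).

\bibitem{CUMP} D. Cruz-Uribe, J. M. Martell and C. P\'erez, \emph{Weighted
weak-type inequalities and a conjecture of Sawyer}, Int. Math. Res. Not. (2005).

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{Some maximal inequalities},
Amer. J. Math. 93 (1971).

\bibitem{GLPT} L. Grafakos, L. Liu, C. P\'erez and R. H. Torres, \emph{The
multilinear strong maximal function}, J. Geom. Anal. 21 (2011).

\bibitem{HP} T. Hyt\"onen and C. P\'erez, \emph{Sharp weighted bounds involving
$A_\infty$}, Anal. PDE 6 (2013).

\bibitem{JMZ} B. Jessen, J. Marcinkiewicz and A. Zygmund, \emph{Note on the
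differentiability of multiple integrals}, Fund. Math. 25 (1935).

\bibitem{Le} A. K. Lerner, \emph{Failure of the linear $A_2$ bound for the strong
maximal operator}, arXiv:2609.14008.

\bibitem{LOPTT} A. K. Lerner, S. Ombrosi, C. P\'erez, R. H. Torres and
R. Trujillo-Gonz\'alez, \emph{New maximal functions and multiple weights for the
multilinear Calder\'on-Zygmund theory}, Adv. Math. 220 (2009).

\bibitem{Lin} K.-C. Lin, \emph{Harmonic analysis on the bidisc}, Ph.D. thesis,
UCLA, 1984.

\bibitem{LP} T. Luque and I. Parissis, \emph{The endpoint Fefferman-Stein
inequality for the strong maximal function}, J. Funct. Anal. 266 (2014).

\bibitem{Me} K. G. Merryfield, \emph{On the area integral, Carleson measures and
$H^p$ in the polydisc}, Indiana Univ. Math. J. 34 (1985).

\bibitem{Mi} T. Mitsis, \emph{The weighted weak type inequality for the strong
maximal function}, J. Fourier Anal. Appl. 12 (2006).

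\bibitem{OR} S. Ombrosi and G. Rey, \emph{Improved weighted bounds for the strong
maximal function}, arXiv:2609.17246.

\bibitem{Pe} C. P\'erez, \emph{A remark on weighted inequalities for general
maximal operators}, Proc. Amer. Math. Soc. 119 (1993).

\bibitem{PR} C. P\'erez and E. Roure-Perdices, \emph{Sawyer-type inequalities for
Lorentz spaces}, arXiv:2003.04167.

\bibitem{ST} H. Saito and H. Tanaka, \emph{The Fefferman-Stein type inequalities
for strong and directional maximal operators in the plane}, arXiv:1610.03186.

\bibitem{Sa} E. Sawyer, \emph{A weighted weak type inequality for the maximal
function}, Proc. Amer. Math. Soc. 93 (1985).

\bibitem{Ta} H. Tanaka, \emph{The Fefferman-Stein type inequality for strong
maximal operator in the higher dimensions}, arXiv:1611.01252.

\bibitem{Wi} J. M. Wilson, \emph{Some two-parameter square function
inequalities}, Indiana Univ. Math. J. 40 (1991).

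\bibitem{ZSX} J. Zhang, H. Saito and Q. Xue, \emph{The Fefferman-Stein type
inequalities for the multilinear strong maximal functions}, arXiv:1707.00155.

\end{thebibliography}

\end{document}
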